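\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{The randomized complexity of finding the maximum with polynomial tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations and Remarks}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

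\begin{document}
\maketitle

\begin{abstract}
We show that $(\frac14+o(1))\log_2^2 n$ polynomial sign tests are necessary and sufficient for finding the largest of $n$ real numbers with any fixed error probability strictly between $0$ and $1$. In particular, the bound $O(\log^2 n)$ of Ting and Yao has the optimal order. The lower bound remains true for analytic tests, and it already applies to deciding which of two lists contains the largest number.
\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification.} Primary: 68Q17, 68W20; Secondary: 14P10, 68P10

\medskip
\noindent\emph{Key words and phrases.} Algebraic decision tree; analytic decision tree; lower bound; maximum; parity test; randomized algorithm; selection

\section{Introduction}

Let $x=(x_1,\ldots,x_n)\in\R^n$ be an unknown point, about which we may ask questions of the form
$$\mbox{``is $f(x)$ negative, zero or positive?''}$$
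An adaptive strategy for such \emph{tests} is a finite ternary tree with outputs at its leaves. It is called a \emph{polynomial} or an \emph{analytic decision tree} if all its functions $f$ are polynomials (of any degree) or real analytic on $\R^n$, respectively. A \emph{randomized} tree of depth $T$ is a probability distribution on trees of depth at most $T$, and its success probability is computed for each input separately. We are interested in the depth needed for finding the index of a largest coordinate of $x$.

For deterministic polynomial trees the answer is $n-1$, by a theorem of Rabin \cite{Rabin} (see also \cite{MPR}). In 1994 Ting and Yao \cite{TY} showed that a randomized tree of depth $O(\log^2n)$ finds the maximum of distinct numbers with error $O(n^{-c})$, for any fixed $c$. Inputs with ties were treated in polylogarithmic depth by Grigoriev, Karpinski and Smolensky \cite{GKS}, and in depth $O(\log^2 n)$ by Ben-Or (unpublished, see \cite{NR}) and Kupfer \cite{Kupfer}. Lam and Ting \cite{LT} found the $k$ largest numbers with $O(\log^2n+k\log n)$ tests. It has remained open whether the square of the logarithm is needed; the lack of a matching lower bound was recently pointed out in \cite[Section~4.1]{Kupfer}. For general polynomial tests we know of no earlier bound beyond $\Omega(\log n)$, which comes from counting outputs. (For the restricted subset minimum tests, a lower bound is attributed to unpublished work of Wigderson and Yao, which we have not seen.) Our two theorems settle the question and also determine the leading constant. All logarithms are to the base $2$.

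\begin{theorem}\label{upper}
There is a randomized polynomial decision tree of depth
$$\tfrac14\log^2n+O\bigl(\log^{3/2}n\,\log\log n\bigr)$$
which finds the index of a largest coordinate of $x$ with probability $1-o(1)$, uniformly in $x\in\R^n$. Its tests have degree $n^{O(1)}$.
\end{theorem}

The constant $\frac14$ cannot be lowered, even if one admits more tests, excludes ties and is content with a small probability of success.

\begin{theorem}\label{lower}
For every $p\in(0,1]$ there is a constant $C$ with the following property. Let $n\ge4$, and assume that a randomized analytic decision tree of depth $T$ does one of the following.
\begin{enumerate}[a)]
\item For every $x\in(-1,1)^n$ with distinct coordinates it finds the index of the largest coordinate with probability at least $p$.
\item For every $x\in(-1,1)^{2n}$ with distinct coordinates it decides whether $\max_{i\le n}x_i>\max_{i>n}x_i$, correctly with probability at least $\frac{1+p}2$.
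\end{enumerate}
Then $T\ge\frac14\log^2n-C\log^{3/2}n\,\sqrt{\log\log n}$.
\end{theorem}

Section~\ref{sec:merge} provides the polynomials from which the tree of Theorem~\ref{upper} is assembled in Section~\ref{sec:upper}. Section~\ref{sec:lower}, which is independent of these two, contains the proof of Theorem~\ref{lower}. There we also deduce that the bound of Lam and Ting has the optimal order for $k\le n^{1-\eta}$, where $\eta>0$ is fixed.

As in the papers cited above, only tests are counted. The polynomials in Theorem~\ref{upper} are explicit, but they are given as very long sums, and we do not claim that they can be evaluated quickly. For error $O(n^{-c})$, Theorem~\ref{lower} and \cite{TY} give the order $\Theta(\log^2n)$, but we do not determine the constant in that case.

We write $[m]:=\{1,\ldots,m\}$ and $X:=X_1,\ldots,X_m$ for indeterminates. The field with two elements is $\F$, and $\langle\cdot,\cdot\rangle$ is the standard bilinear form over it. The symbols $\Prob$, $\E$, $\Var$ and $\one$ denote probability, expectation, variance and indicator function.

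\section{Merging tests}\label{sec:merge}

Throughout this section $m\ge2$, and $E$ is the set of two-element subsets of $[m]$, called \emph{pairs}.

\begin{notations}\label{not:hier}\leavevmode
\begin{enumerate}[a)]
\item A \emph{hierarchy} on $[m]$ is a rooted binary tree whose nodes, called \emph{clusters}, are subsets of $[m]$. The root is $[m]$, the leaves are the singletons, and each inner node is the disjoint union of its two children. The children are not ordered.
\item A bijection $\sigma:E\to[\,|E|\,]$ defines a hierarchy $H_\sigma$ by Kruskal's procedure (single linkage). Start with the partition into singletons and run through the pairs $e$ by increasing $\sigma(e)$. Whenever $e$ joins two different classes, merge them. The pairs which cause the mergers leading to a cluster $v$ form a spanning tree of $v$.
\item Fix multipliers $\theta_e\in[1,2)$ for $e\in E$, and a number $\eta\in(0,1]$. For $x\in\R^m$ and $e=\{a,b\}$ let $\delta_e:=\theta_e|x_a-x_b|$. We call $x$ \emph{separated} if its coordinates are distinct and $|\log\delta_e-\log\delta_f|\ge\eta$ for $e\ne f$. In this case $\sigma_x$ denotes the numbering of the pairs by increasing $\delta_e$, and $H(x):=H_{\sigma_x}$.
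\item For separated $x$ let
$$R_\sigma(x):=\max\{\delta_e/\delta_f:\ \sigma(e)\le\sigma(f)\}.$$
Then $R_{\sigma_x}(x)=1$, and $R_\sigma(x)\ge2^\eta$ for $\sigma\ne\sigma_x$.
\end{enumerate}
\end{notations}

\begin{lemma}\label{intervals}
If $x$ is separated, then every cluster $v$ of $H(x)$ is an interval, that is, $a,b\in v$ and $x_a<x_c<x_b$ imply $c\in v$.
\end{lemma}
\begin{proof}
Otherwise consider the first merger which produces a set that is not an interval, and let it be caused by $\{a,b\}$. Then $x_c$ lies between $x_a$ and $x_b$ for some $c$ in a third class, and we may assume $|x_a-x_c|\le\frac12|x_a-x_b|$. This gives $\delta_{\{a,c\}}<\delta_{\{a,b\}}$. So $a$ and $c$ are already in the same class, a contradiction.
\end{proof}

Thus every inner node of $H(x)$ has an \emph{upper} and a \emph{lower} child.

\begin{definition}
Let $x$ be separated, $i\in[m]$ and $2\le s\le m$. Consider the smallest cluster of $H(x)$ which contains $i$ and has at least $s$ elements. We put $z(i,s):=1$ if $i$ lies in its upper child, and $z(i,s):=-1$ otherwise.
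\end{definition}

Polynomials which have the desired sign in different regions can be added up after multiplication by high powers of non-negative weights. Averkov and Br\"ocker \cite[Section~4]{AB} use this technique, together with the H\"ormander--{\L}ojasiewicz inequality, to describe polytopes by few inequalities. We need a version with explicit weights and exponent.

\begin{proposition}[Merging local tests]\label{merge}
Let a polynomial $g_\sigma\in\R[X]$ of degree at most one be given for every $\sigma$. Then there is a polynomial $g$ of degree at most $m^{O(1)}/\eta$ such that $\sign g(x)=\sign g_{\sigma_x}(x)$ for every separated $x$ which satisfies
\begin{equation}\label{domination}
g_{\sigma_x}(x)\ne0\qquad\mbox{and}\qquad|g_\sigma(x)|\le m^3R_\sigma(x)\,|g_{\sigma_x}(x)|\quad\mbox{for all }\sigma.
\end{equation}
\end{proposition}
\begin{proof}
Let $N$ be the least integer with $2^{\eta(2N-1)}\ge m^3|E|!$, and put
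$$w_\sigma:=\prod_{e=\{a,b\}\in E}\bigl(\theta_e(X_a-X_b)\bigr)^{2\sigma(e)},\qquad g:=\sum_\sigma w_\sigma^N g_\sigma.$$
If $\sigma(e)<\sigma(f)$ and $\delta_e>\delta_f$, then exchanging the numbers of $e$ and $f$ multiplies $w_\sigma(x)$ by at least $(\delta_e/\delta_f)^2$. Hence $\sigma_x$ maximizes $w_\sigma(x)$, and moreover $w_{\sigma_x}(x)\ge R_\sigma(x)^2w_\sigma(x)$. For $\sigma\ne\sigma_x$ we obtain
$$\frac{w_\sigma(x)^N|g_\sigma(x)|}{w_{\sigma_x}(x)^N|g_{\sigma_x}(x)|}\le m^3R_\sigma(x)^{1-2N}\le\frac1{|E|!}.$$
There are fewer than $|E|!$ such $\sigma$, so the summand of $\sigma_x$ determines the sign.
\end{proof}

\begin{proposition}[Questions which cost one test]\label{questions}
Each of the following quantities equals, for all separated $x$, the sign at $x$ of one polynomial of degree at most $m^{O(1)}/\eta$:
\begin{enumerate}[a)]
\item $\chi(H(x))$, where $\chi$ is any function from hierarchies to $\{-1,1\}$;
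\item $\prod_{s\in S}z(i,s)$, where $i\in[m]$ and $S\subseteq\{2,\ldots,m\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
a) Apply Proposition~\ref{merge} to the constants $g_\sigma:=\chi(H_\sigma)$.

b) Since we can multiply polynomials, it suffices to treat $S=\{s\}$. Let $v_\sigma$ be the smallest cluster of $H_\sigma$ with $i\in v_\sigma$ and $|v_\sigma|\ge s$. Let $v'_\sigma\ni i$ and $v''_\sigma$ be its children, and put
$$g_\sigma:=\sum_{a\in v'_\sigma}\sum_{b\in v''_\sigma}(X_a-X_b).$$
Fix a separated $x$, and write $v:=v_{\sigma_x}$ and $\diam u:=\max_{a,b\in u}|x_a-x_b|$. By Lemma~\ref{intervals}, all summands of $g_{\sigma_x}(x)$ have the sign $z(i,s)$, and $|g_{\sigma_x}(x)|\ge\diam v$.

Now let $\sigma$ be arbitrary. As $|v'_\sigma|<s\le|v|$, there is some $j\in v\setminus v'_\sigma$. Just before $v_\sigma$ is formed, $i$ and $j$ lie in different classes, so the pair $f:=\{i,j\}$ has not yet been processed. Therefore every pair $e=\{a,b\}$ in the spanning tree of $v_\sigma$ satisfies $\sigma(e)\le\sigma(f)$, and
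$$|x_a-x_b|\le\delta_e\le R_\sigma(x)\delta_f\le2R_\sigma(x)\diam v.$$
It follows that $\diam v_\sigma\le2mR_\sigma(x)\diam v$. Since $g_\sigma$ has at most $m^2/4$ summands, \eqref{domination} holds, and Proposition~\ref{merge} applies.
\end{proof}

Ties can be removed at little cost. Counting them by elementary symmetric functions and then isolating one summand is the method of \cite[Section~2]{Kupfer}, which builds on a construction of Ben-Or. There it is applied to products of differences, while we need it for arbitrary tests.

\begin{proposition}[Removing ties]\label{ties}
Assume that for every $r\le m$ a randomized polynomial tree of depth $T$ finds the maximum of $r$ distinct numbers with error at most $\eps$. Then one of depth $T+O(\log m)$ finds a maximum of $m$ arbitrary numbers with error at most $\eps$. The degrees increase by at most $m^2$.
\end{proposition}
\begin{proof}
Let $D(x):=\{\{a,b\}\in E:x_a\ne x_b\}$. The $j$th elementary symmetric function of the numbers $(x_a-x_b)^2$ is positive if and only if $j\le|D(x)|$. So binary search finds $q:=|D(x)|$ with $O(\log m)$ tests. From then on, for any polynomials $g_D$, the polynomial
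$$\sum_{D\subseteq E,\ |D|=q}g_D\prod_{\{a,b\}\in D}(X_a-X_b)^2$$
has the same sign at $x$ as $g_{D(x)}$, because all other summands vanish at $x$. In other words, our tests may depend on $D(x)$. This set determines the set $I$ of indices at which a value occurs in $x$ for the first time. We draw the given trees for all $r$ and simulate the one for $r=|I|$ on $(x_i)_{i\in I}$, filling up with constant tests to length $T$. Its output is a function of $D(x)$ and the answers. We read off its binary digits by $\lceil\log m\rceil$ further tests with $g_D=\pm1$.
\end{proof}

\section{Finding the maximum with few tests}\label{sec:upper}

We shall guess the way to the maximum in the hierarchy and pay for every wrong turn. The next lemma shows how to guess.

\begin{lemma}\label{marks}
In a hierarchy let every inner node $v$, independently of the others, mark exactly one of its children $v',v''$, in such a way that $v'$ stays unmarked with probability
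$$\frac{\log(|v|/|v'|)}{\log(|v|/|v'|)+\log(|v|/|v''|)}.$$
For a cluster $u$ and $j\in u$ let $W$ be the number of unmarked clusters $w$ with $j\in w\subsetneq u$. Then $\Var W\le\E W\le\frac12\log|u|$.
\end{lemma}
\begin{proof}
The denominator is at least $2$, since $|v'||v''|\le|v|^2/4$. Along the chain from $u$ to $\{j\}$ the numerators add up to $\log|u|$. Finally, $W$ is a sum of independent indicators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $n$ be large and put
$$L:=\lceil\log n\rceil,\quad\kappa:=\lceil\sqrt L\,\rceil,\quad k:=\lceil L/\kappa\rceil,\quad\lambda:=\lceil3\log L\rceil,\quad\eta:=n^{-5}.$$
By Proposition~\ref{ties} it suffices to treat $r$ distinct numbers, $2\le r\le n$, with bounds depending only on $n$. We permute the coordinates uniformly at random. We also choose the $\log\theta_e$ independently and uniformly in $[0,1)$. Two given pairs violate the condition in \ref{not:hier}c) with probability at most $2\eta$. Hence, with probability at least $1-1/n$, all vectors $(x_1,\ldots,x_m)$ with $2\le m\le r$ are separated. Assume that this is so.

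We first describe a procedure which finds the index $i^*$ of the largest among $x_1,\ldots,x_m$, starting from a given index $i_0\in[m]$. Let $\rho:=|\{i\in[m]:x_i\ge x_{i_0}\}|$ and $H:=H(x_1,\ldots,x_m)$. For $i\in[m]$ let $s(i)$ be the size of the smallest cluster containing $i$ and $i^*$. If $i\ne i^*$, let $u(i)$ be the child of this cluster which does not contain $i$. It contains $i^*$, so it is the upper child. In particular $|u(i_0)|<\rho$. Note that $u(i)$ is determined by $H$, $i$ and $s(i)$.

We have $z(i,s)=1$ for $s>s(i)$, and $z(i,s(i))=-1$ if $i\ne i^*$. So, for $t\ge1$ and a uniformly random set $S\subseteq\{t+1,\ldots,m\}$, the product $\prod_{s\in S}z(i,s)$ is always $1$ if $s(i)\le t$, and is $-1$ with probability $\frac12$ otherwise. (Random products are used in the same way in \cite{TY}.) By Proposition~\ref{questions}b), the \emph{threshold question} ``is $s(i)>t$?'' can be answered by $\lambda$ tests with error at most $L^{-3}$. For the moment we suppose that all these answers are right.

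Draw a uniform random number in $[0,1]$ for every subset of $[m]$, and use these numbers to mark all hierarchies on $[m]$ as in Lemma~\ref{marks}. Once the numbers are drawn, the marks of $H$ are a function of $H$. The procedure is the following.
\begin{enumerate}[i)]
\item Find $s(i_0)\in[m]$ by binary search. If $s(i_0)=1$, return $i_0$. Otherwise let $u:=u(i_0)$ and ask for the number $b:=|u|$.
\item Ask for the index $i$ which is reached from $u$ by passing to marked children as long as possible.
\item Find $s(i)\in[b]$ by binary search. If $s(i)=1$, return $i$. Otherwise let $u:=u(i)$ and go to ii).
\end{enumerate}
The tree never asks for the set $u$ itself. But $u$ is a function of $H$ and of earlier answers, and hence so are $b$ and $i$. By Proposition~\ref{questions}a), each of these two numbers is obtained with $\lceil\log m\rceil$ tests. (On hierarchies which do not fit the earlier answers we define $\chi$ arbitrarily.)

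In iii) both $i$ and $i^*$ lie in $u$, so that indeed $s(i)\le|u|\le b$. If $i\ne i^*$, then $u(i)$ is the largest unmarked cluster $w$ with $i^*\in w\subsetneq u$. Let $W$ be the number from Lemma~\ref{marks} for $u(i_0)$ and $i^*$, with $W:=0$ if $i_0=i^*$. Then ii) is executed at most $1+W$ times, and the procedure returns $i^*$ after at most
\begin{equation}\label{phase}
(\lambda+1)\lceil\log m\rceil+(1+W)\bigl(\lceil\log m\rceil+\lambda\lceil\log\rho\rceil\bigr)
\end{equation}
tests, where $\Var W\le\E W\le\frac12\log\rho$.

Now let $m_j:=\min\{r,2^{j\kappa}\}$, so that $m_0=1$ and $m_k=r$. For $j=1,\ldots,k$ we run the procedure with $m=m_j$ and fresh marks, starting from the index of the largest among $x_1,\ldots,x_{m_{j-1}}$. Denote the corresponding values of $\rho$ and $W$ by $\rho_j$ and $W_j$. Due to the random permutation, each of the $m_j-m_{j-1}$ new numbers exceeds the old maximum with probability $1/(m_{j-1}+1)$. Thus $\E\rho_j=(m_j+1)/(m_{j-1}+1)\le2^\kappa$. By Markov's inequality, $\rho_j\le2^\kappa L$ holds for all $j$ with probability at least $1-k/L$.

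Fix a permutation and multipliers with the above properties. Then the $W_j$ are independent, and $\Var W_j\le\E W_j\le\frac12(\kappa+\log L)$. By \eqref{phase}, the total number of tests is at most
$$Y:=\sum_{j=1}^k\Bigl((\lambda+1)j\kappa+(1+W_j)\bigl(j\kappa+\lambda\lceil\kappa+\log L\rceil\bigr)\Bigr).$$
Since $k\le\kappa$ and $k\kappa\le L+\kappa$, we get
$$\E Y\le\frac\kappa2\sum_{j=1}^kj\kappa+O(L^{3/2}\log L)\le\frac{L^2}4+C_0L^{3/2}\log L$$
with an absolute constant $C_0$, and $\Var Y=O(k\kappa L^2)=O(L^3)$.

We stop with an arbitrary output if an answer is out of range, or if more than $T:=\frac14L^2+(C_0+1)L^{3/2}\log L$ tests would be needed. By Chebyshev's inequality, $\Prob(Y>T)=O(1/\log^2L)$. At most $T$ threshold questions are asked, so the probability that one of them is answered wrongly is at most $TL^{-3}$. Altogether the error is $o(1)$. The degree bound follows from Propositions~\ref{questions} and~\ref{ties}.
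\end{proof}

\section{The lower bound for analytic tests}\label{sec:lower}

Until the proof of Theorem~\ref{lower} we assume $n=2^L$ with $L\ge2$. Let $\omega$ be a uniformly random linear ordering of $[n]$.

\begin{notations}\label{not:levels}\leavevmode
\begin{enumerate}[a)]
\item For $d=0,\ldots,L$ cut $[n]$ into $2^d$ \emph{blocks} of equal size which are intervals with respect to $\omega$. Let $P_d$ be the unordered set of these blocks, and let $A_d\in P_d$ be the highest one. We identify $A_L$ with its only element, the maximum of $\omega$.
\item Put $U_d:=(P_d,\ldots,P_L)$ and $U:=U_0$. Thus $U$ is a hierarchy, and $U_d$ is what remains of it when the levels above $d$ are forgotten. For $d<L$ the relation of being siblings is a perfect matching $M_d$ of $P_{d+1}$. The pair $(M_d,U_{d+1})$ determines $U_d$.
\item For $d<L$ and $B\in P_d$ let $B'$ be the child of $B$ containing the least integer in $B$, and let $B''$ be the other child. Put $\phi_d(B):=0$ if $B'$ is the higher child and $\phi_d(B):=1$ otherwise. We call $\phi_d(B)$ the \emph{orientation} of $B$. The orderings $\omega$ correspond bijectively to the tuples $(U,\phi_0,\ldots,\phi_{L-1})$ with arbitrary $\phi_d\in\F^{P_d}$.
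\item Given $U$, the orientations are independent fair bits. Hence $A_L$ is independent of $U$. Consequently, given $(A_L,U_{d+1})$, the matching $M_d$ is uniformly distributed among all perfect matchings of $P_{d+1}$. Also, $(A_L,U_{d+1})$ determines $A_{d+1},\ldots,A_L$.
\end{enumerate}
\end{notations}

\begin{definition}
A \emph{layered test} is a function of the form
$$\ell(\omega)=b(U)+\sum_{d=0}^{L-1}\langle c_d(U_d),\phi_d\rangle\in\F,$$
where $b(U)\in\F$ is an arbitrary function of $U$, and $c_d(U_d)\in\F^{P_d}$ is an arbitrary function of $U_d$. A \emph{layered tree} is a binary decision tree with input $\omega$ and layered tests.
\end{definition}

The essential restriction is that $c_d$ does not depend on the levels above $d$. We now construct inputs on which every analytic test is layered.

Number the blocks $B\in P_d$, $d<L$, by $k(B)=2^d,\ldots,2^{d+1}-1$ in the order of their least integers. Let $h_0:=(1,\ldots,1)$ and $h_{k(B)}:=\one_{B'}-\one_{B''}\in\R^n$. For each $d\le L$, the vectors $h_0,\ldots,h_{2^d-1}$ form an orthogonal basis of the space $V_d$ of vectors which are constant on the blocks of $P_d$. For $r\in\mathbb N$ and $\psi\in\F^q$, where $q\ge0$, let $\eps_k:=\exp(-r^{k+1})$ and
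\begin{align*}
x(\omega,r)&:=\eps_0h_0+\sum_{d=0}^{L-1}\sum_{B\in P_d}(-1)^{\phi_d(B)}\eps_{k(B)}h_{k(B)}\in\R^n,\\
y(\psi,r)&:=\bigl((-1)^{\psi_i}\eps_{n+i-1}\bigr)_{i=1,\ldots,q}\in\R^q.
\end{align*}
Both points tend to $0$ as $r\to\infty$. If $i$ lies in the higher and $j$ in the lower child of $B$, then
\begin{equation}\label{gaps}
x_i(\omega,r)-x_j(\omega,r)=(2+o(1))\,\eps_{k(B)}.
\end{equation}
So for large $r$ the coordinates of $x(\omega,r)$ are distinct and ordered according to $\omega$.

Replacing an analytic test by its leading term at points with rapidly decreasing coordinates is the method of \cite{GKS}. In our situation the coordinate system varies with the input, and we have to control how the leading term depends on it.

\begin{proposition}[Analytic tests are layered]\label{leading}
Let $f\ne0$ be analytic on $\R^n\times\R^q$. Then there are a layered test $\ell$ and a vector $w\in\F^q$ such that, for all sufficiently large $r$ and all $\omega,\psi$,
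$$\sign f\bigl(x(\omega,r),y(\psi,r)\bigr)=(-1)^{\ell(\omega)+\langle w,\psi\rangle}.$$
\end{proposition}
\begin{proof}
Regard $h_0,\ldots,h_{n-1}$ as vectors in $\R^n\times\R^q$, and let $h_n,\ldots,h_{n+q-1}$ be the unit vectors of the second factor. For each $U$, the function $F(t):=f(\sum_kt_kh_k)$ is given near $0$ by a non-zero power series. Order the exponents by declaring $\alpha<\beta$ if $\alpha_k<\beta_k$ for the largest $k$ with $\alpha_k\ne\beta_k$. In that case $\eps^\beta/\eps^\alpha\to0$ as $r\to\infty$.

Let $at^\alpha$ be the non-zero term of $F$ with the least exponent. By Dickson's lemma, the support of $F$ has finitely many componentwise minimal elements $\beta$, and $\alpha$ is one of them. Grouping terms, we write $F=\sum_\beta t^\beta F_\beta$ with convergent series $F_\beta$ and $F_\alpha(0)=a$. Hence $F(t)=(a+o(1))t^\alpha$ at the points with $t_k=\pm\eps_k$. For large $r$ the sign in question is therefore
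$$\sign a\cdot\prod_{d<L}\prod_{B\in P_d}(-1)^{\alpha_{k(B)}\phi_d(B)}\cdot\prod_{i=1}^q(-1)^{\alpha_{n+i-1}\psi_i}.$$

Here $a$ and $\alpha$ depend only on $U$. It remains to show that, for $d=0,\ldots,L$, the tail $(\alpha_k)_{k\ge2^d}$ depends only on $U_d$. For $d=L$ this says that the exponents belonging to $\psi$ do not depend on $\omega$. Expand
$$f\Bigl(v+\sum_{k\ge2^d}t_kh_k\Bigr)=\sum_\gamma f_\gamma(v)\,t^\gamma,\qquad v\in V_d,$$
with analytic germs $f_\gamma$ at $0\in V_d$. As $h_0,\ldots,h_{2^d-1}$ is a basis of $V_d$, the tail of $\alpha$ is the least $\gamma$ with $f_\gamma\ne0$. This description involves only the space $V_d$ and the vectors $h_k$ with $k\ge2^d$, and these are determined by $U_d$.
\end{proof}

\begin{proposition}\label{main}
Consider a layered tree of depth at most $T$, where $T\ge1$, in which every leaf carries a list of at most $T$ elements of $[n]$. Assume that, with probability at least $p>0$, the list at the leaf reached by $\omega$ contains $A_L$. Then
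$$T\ge\frac{L(L-1)}4-3L\log\frac{3T}p-\frac{L^{3/2}}2\sqrt{\frac{1+2\log(1+T^2)}p}.$$
\end{proposition}

\begin{proof}
In Steps~1 and~2 we show that a successful tree has to expose the orientations of almost all the blocks $A_d$. Until the orientation of $A_d$ is exposed, its two children are interchangeable (Step~3). In Step~4 we use this to see that the answers received by then, together with the name of one child, carry on average about $d/2$ bits on the matching $M_d$. These amounts add up over the levels, and their sum is essentially bounded by $T$ (Step~5). Step~6 shows that the tree is rarely lucky on many levels at once, and Step~7 collects the estimates.

\emph{Step~1: Notations and Remarks.} By adding constant tests we arrange that all leaves have depth $T$. Let $\nu_1,\ldots,\nu_{T+1}$ be the nodes visited by $\omega$, so that the $t$th test is made at $\nu_t$. Let $c^\nu_d$ be the coefficient vectors of the test at an inner node $\nu$. We denote by $K_d(\nu,U_d)$ the set of those $B\in P_d$ whose unit vector lies in the span of the vectors $c_d^{\nu'}(U_d)$, where $\nu'$ runs through $\nu$ and its ancestors. These sets increase along every path, and
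\begin{equation}\label{small}
|K_d(\nu,U_d)|\le T.
\end{equation}
For $d<L$ let
$$\tau_d:=\min\{t\in[T]:\ A_d\in K_d(\nu_t,U_d)\},$$
with $\tau_d:=\infty$ if there is no such $t$. Let $Z$ be the number of $d$ with $\tau_d=\infty$, and let $S$ be the event that the list at $\nu_{T+1}$ contains $A_L$.

\emph{Step~2: Few levels are skipped.} Fix $t\in[T]$ and $e\in\{0,\ldots,L\}$. Let $\Lambda\subseteq P_e$ be a set of at most $T$ blocks which depends only on $U$ and $\nu_{t+1}$. We claim that
\begin{equation}\label{pending}
\E\bigl(\one_{\{A_e\in\Lambda\}}\,2^{|\{d<e\,:\,\tau_d>t\}|}\bigr)\le T.
\end{equation}
Condition on $U$, on $\nu_{t+1}$ and on all the values $\langle c_d^{\nu_s}(U_d),\phi_d\rangle$ with $d<L$ and $s\le t$. For fixed $U$, these linear equations already force the path to $\nu_{t+1}$. So the $\phi_d$ are now independent, and each is uniform on the affine subspace defined by its equations. In particular, $\phi_d(B)$ is a fair bit unless $B\in K_d(\nu_t,U_d)$.

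Take $B\in\Lambda$, let $B_d\in P_d$ be its ancestors, and let $j$ be the number of $d<e$ with $B_d\notin K_d(\nu_t,U_d)$. The event $A_e=B$ prescribes $\phi_d(B_d)$ for every $d<e$, so its conditional probability is at most $2^{-j}$. On this event the exponent in \eqref{pending} equals $j$. Summation over $B$ proves the claim.

Taking $t=T$, $e=L$ and for $\Lambda$ the list at the leaf, we get
\begin{equation}\label{Z}
\E(\one_S2^Z)\le T.
\end{equation}
Next, for $e<L$ let $Z_e$ be the number of $d<e$ with $\tau_e<\tau_d$. It vanishes if $\tau_e=\infty$. We apply \eqref{pending} with $\Lambda=K_e(\nu_t,U_e)$ for each possible value $t$ of $\tau_e$, and obtain $\E2^{Z_e}\le1+T^2$. By Jensen's inequality,
\begin{equation}\label{inversions}
\sum_{d<e}\Prob(\tau_e<\tau_d)=\E Z_e\le\log(1+T^2)\qquad\mbox{for each }e<L.
\end{equation}

\emph{Step~3: An involution.} Fix $d<L$ and suppose that $\tau_d=t<\infty$. By the minimality of $t$ there is a vector $v\in\F^{P_d}$ with $v(A_d)=1$ and $\langle c_d^{\nu_s}(U_d),v\rangle=0$ for all $s<t$. We choose $v$ as a function of $(\nu_t,U_d,A_d)$. Let $\iota_d(\omega)$ be the ordering which arises when $\phi_d$ is replaced by $\phi_d+v$.

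This change preserves $U$, the blocks $A_0,\ldots,A_d$ and the first $t-1$ answers. Hence it preserves $\nu_1,\ldots,\nu_t$, the time $\tau_d$ and the vector $v$. It replaces $A_{d+1}$ by its sibling. If we put $\iota_d(\omega):=\omega$ in the case $\tau_d=\infty$, then $\iota_d$ is an involution of the set of orderings. In particular it preserves probabilities.

\emph{Step~4: The contribution of one level.} Fix $d<L$, an inner node $\nu$ and a possible value $u$ of $U_{d+1}$. Let $\calM$ be the set of perfect matchings of the corresponding partition $P_{d+1}$. We write $M(a)$ for the partner of the block $a$ in $M\in\calM$. Consider the event
$$D:=\{U_{d+1}=u,\ \tau_d<\infty,\ \nu_{\tau_d}=\nu\}.$$
If $\Prob(D)>0$, let
$$\mu(M,a):=\Prob(M_d=M,\ A_{d+1}=a\mid D),\qquad\mu(a):=\sum_{M\in\calM}\mu(M,a),$$
and put
$$g_{d,\nu}(u,a,M):=|\calM|\,\frac{\mu(M,a)}{\mu(a)}.$$
If $\Prob(D)=0$ or $\mu(a)=0$, we put $g_{d,\nu}(u,a,M):=1$ instead. In all cases $g_{d,\nu}(u,a,\cdot)$ is non-negative and has mean $1$ on $\calM$. On the event $\tau_d<\infty$ we define the positive random variables
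$$G_d:=g_{d,\nu_{\tau_d}}(U_{d+1},A_{d+1},M_d),\qquad G'_d:=G_d\circ\iota_d.$$
By Step~3, $G'_d$ is given by the same formula as $G_d$, with $M_d(A_{d+1})$ in place of $A_{d+1}$.

Assume $\Prob(D)>0$. Since $\iota_d$ preserves $D$, we have $\mu(M,a)=\mu(M,M(a))$. By \eqref{small}, for each $M$ there are at most $2T$ blocks $a$ with $\mu(M,a)>0$. Two distinct blocks are partners in a fraction $1/(2^{d+1}-1)\le2^{-d}$ of all matchings, so that
$$\sum_{M,a}\mu(a)\mu(M(a))\le2^{-d}|\calM|.$$
These three facts and the Cauchy--Schwarz inequality yield
\begin{align*}
\E\bigl((G_dG'_d)^{-1/2}\mid D\bigr)&=\frac1{|\calM|}\sum_{\mu(M,a)>0}\sqrt{\mu(a)\mu(M(a))}\\
&\le\frac1{|\calM|}\sqrt{2T|\calM|}\,\sqrt{2^{-d}|\calM|}=\sqrt{2T}\;2^{-d/2}.
\end{align*}

On the event $\tau_d<\infty$ let
\begin{align*}
\gamma_d&:=\min\{d,\max\{0,\log G_d\}\},&\gamma'_d&:=\gamma_d\circ\iota_d,\\
\Delta_d&:=\tfrac12(d-\gamma_d-\gamma'_d),&\xi_d&:=\tfrac12(\gamma_d-\gamma'_d),
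\end{align*}
and let all four variables be $0$ on its complement. If $\tau_d<\infty$, then $\gamma_d+\gamma'_d\ge\min\{d,\log(G_dG'_d)\}$, and hence $2^{\Delta_d}\le1+2^{d/2}(G_dG'_d)^{-1/2}$. The events $D$ form a partition of $\{\tau_d<\infty\}$. Thus
\begin{equation}\label{Delta}
\E2^{\Delta_d}\le1+\sqrt{2T}\le3T.
\end{equation}

\emph{Step~5: Adding up the levels.} For a fixed leaf $\lambda$ consider the random variables
$$\Gamma_{d,\lambda}:=\frac1{T+1}\Bigl(1+\sum_\nu g_{d,\nu}(U_{d+1},A_{d+1},M_d)\Bigr),$$
where $\nu$ runs through the $T$ inner nodes on the path to $\lambda$. They are defined for all $\omega$, whether $\omega$ reaches $\lambda$ or not. By \ref{not:levels}d), we have $\E(\Gamma_{d,\lambda}\mid A_L,U_{d+1})=1$, and the $\Gamma_{e,\lambda}$ with $e>d$ are functions of $(A_L,U_{d+1})$. Taking conditional expectations successively for $d=0,\ldots,L-1$, we find $\E\prod_d\Gamma_{d,\lambda}=1$.

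If $\omega$ reaches $\lambda$, then $2^{\gamma_d}\le(T+1)\Gamma_{d,\lambda}$ for all $d$. Summing over the $2^T$ leaves, we get
\begin{equation}\label{gamma}
\E\,2^{\gamma_0+\cdots+\gamma_{L-1}}\le2^T(T+1)^L.
\end{equation}

\emph{Step~6: The variables $\xi_d$ are almost orthogonal.} Let $d<e<L$. Where $\tau_d$ is finite, $\xi_d$ is a function of $U$, $A_{d+1}$ and $\nu_{\tau_d}$. Where $\tau_e$ is finite, $\iota_e$ preserves $U$, $A_0,\ldots,A_e$, $\tau_e$ and $\nu_1,\ldots,\nu_{\tau_e}$. Hence $\iota_e$ maps the event $\{\tau_d\le\tau_e<\infty\}$ onto itself, and on this event it preserves $\xi_d$ and reverses the sign of $\xi_e$. So this event contributes nothing to $\E(\xi_d\xi_e)$. Neither does the event $\tau_e=\infty$. Since $|\xi_d|,|\xi_e|\le L/2$, we conclude that $|\E(\xi_d\xi_e)|\le\frac14L^2\,\Prob(\tau_e<\tau_d)$. Now \eqref{inversions} gives
\begin{equation}\label{xi}
\E\Bigl(\sum_d\xi_d\Bigr)^2\le\frac{L^3}4\bigl(1+2\log(1+T^2)\bigr).
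\end{equation}

\emph{Step~7: Conclusion.} If $\tau_d<\infty$, then $\frac d2=\gamma_d+\Delta_d-\xi_d$. Therefore every $\omega$ satisfies
\begin{equation}\label{pointwise}
\frac{L(L-1)}4\le\sum_d\gamma_d+\sum_d\Delta_d+\frac L2Z-\sum_d\xi_d.
\end{equation}
We take expectations conditional on $S$. Jensen's inequality gives $\E(Y\mid S)\le\log(\E(\one_S2^Y)/p)$ for every random variable $Y$. By \eqref{gamma}, \eqref{Delta} and \eqref{Z}, the first three terms on the right of \eqref{pointwise} contribute at most
$$T+L\log(T+1)+\log\frac1p+L\log\frac{3T}p+\frac L2\log\frac Tp\le T+3L\log\frac{3T}p.$$
For the last term we use $\E(|Y|\mid S)\le(\E Y^2/p)^{1/2}$ and \eqref{xi}. This gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $L:=\lfloor\log n\rfloor$. Only inputs near the origin will be used. So we may fix the surplus coordinates at distinct values in $(-1,-\frac12)$ and assume $n=2^L$; this changes $\log^2n$ by $O(L)$. We may also assume $1\le T\le L^2$. Tests which vanish identically can be omitted. For $T\le L^2$ the bound in Proposition~\ref{main} is $\frac14L^2-O(L^{3/2}\sqrt{\log L})$, with a constant depending only on $p$. Thus it suffices to produce a layered tree as in that proposition.

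a) Let $\mathcal T$ be a deterministic analytic tree. We apply Proposition~\ref{leading} with $q=0$ to its finitely many tests. This gives a layered tree which, for all sufficiently large $r$, has the same output on each $\omega$ as $\mathcal T$ has on $x(\omega,r)$. By \eqref{gaps}, the correct output is $A_L$. So the fraction of those $\omega$ for which $\mathcal T$ is correct on $x(\omega,r)$ converges, as $r\to\infty$, to the success probability of the layered tree. The mean of this fraction over the random choice of $\mathcal T$ is at least $p$ for all large $r$. By dominated convergence, one of the layered trees succeeds with probability at least $p$. Its lists have one element.

b) Substitute $(x+y,x-y)$ for the input, where $x=x(\omega,r)$, $y=y(\psi,r)$, and $\psi$ is uniform in $\F^n$ and independent of $\omega$. By \eqref{gaps}, for large $r$ the $2n$ coordinates are distinct, and the largest one lies in the first half if and only if $\psi_{A_L}=0$. We argue as in a), now with $q=n$. This yields a deterministic tree of depth at most $T$, with tests of the form $\ell(\omega)+\langle w,\psi\rangle$, which computes $\psi_{A_L}$ with probability at least $\frac{1+p}2$.

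Attach to each leaf the list of those $i\in[n]$ whose unit vector lies in the span of the vectors $w$ on the path to this leaf. It has at most $T$ elements. For fixed $\omega$, the vectors $\psi$ which lead to a given leaf form an affine subspace, if there are any. If $A_L$ is not on the list, then $\psi_{A_L}$ is a fair bit on this subspace, and the output is correct with conditional probability $\frac12$. Consequently $A_L$ is on the list with probability at least $p$. The same is then true for some fixed $\psi$, and for fixed $\psi$ the tree is layered.
\end{proof}

\begin{corollary}
Fix $\eps,\eta\in(0,1)$ and let $1\le k\le n^{1-\eta}$. The least depth of a randomized polynomial tree which finds the set of indices of the $k$ largest of $n$ distinct numbers with error at most $\eps$ is $\Theta(\log^2n+k\log n)$.
\end{corollary}
\begin{proof}
By \cite{LT}, depth $O(\log^2n+k\log n)$ suffices for error $O(n^{-c})$, where $c>1$ is any constant. Conversely, a tree of depth $T$ has at most $3^T$ outputs. Averaging over $\binom nk$ inputs with different correct outputs gives $3^T\ge(1-\eps)\binom nk\ge(1-\eps)n^{\eta k}$. Furthermore, if we fix $k-1$ coordinates at the values $2,\ldots,k$, then the tree finds the maximum of $n-k+1$ distinct numbers in $(-1,1)$. So $T=\Omega(\log^2n)$ by Theorem~\ref{lower}a).
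\end{proof}

\begin{remark}
Inputs with extremely close coordinates are unavoidable in Theorem~\ref{lower}. Suppose that the $x_i$ are positive and that the largest one exceeds all others by a known factor greater than $1$. Then, for a suitable $N$, the sign of $\sum_{i\in I}x_i^N-\sum_{i\notin I}x_i^N$ tells whether the index of the maximum lies in $I$. On such inputs $\lceil\log n\rceil$ deterministic tests suffice.
\end{remark}

\end{document}
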